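\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm,times}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{mtheo}{Theorem}
\renewcommand{\themtheo}{\Alph{mtheo}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{classical}{Theorem}
\numberwithin{equation}{section}

\newcommand{\eqdef}{\stackrel{\scriptscriptstyle\rm def}{=}}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Leb}{Leb}
\DeclareMathOperator{\Sat}{Sat}
\DeclareMathOperator{\Diff}{Diff}
\def\bR{\mathbb R}
\def\bT{\mathbb T}
\def\bZ{\mathbb Z}
\def\bS{\mathbb S}
\def\bt{\mathbf t}
\def\cC{\mathcal C}
\def\cH{\mathcal H}
\def\cT{\mathcal T}
\def\cU{\mathcal U}
\def\htop{h_{\rm top}}

\title[Minimal positive entropy diffeomorphisms]
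{Minimal positive entropy diffeomorphisms\\in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By a theorem of Katok, a minimal smooth surface diffeomorphism has zero topological entropy, while Herman gave a minimal example with positive entropy in dimension four. We settle the remaining dimension. Minimal $C^\infty$ diffeomorphisms with positive entropy exist on the three-torus, on the three-sphere, and on every closed connected manifold of dimension at least three with a locally free circle action. In dimension three, positive entropy can be carried by an absolutely continuous ergodic measure. The proof runs a repeat-and-tail cascade in a group of diffeomorphisms.
\end{abstract}

\maketitle

\section{Introduction}

We consider diffeomorphisms $f$ of a closed connected manifold $M$ which are \emph{minimal}, meaning that all their orbits are dense. Herman asked whether such a diffeomorphism can have positive topological entropy $\htop(f)$, see \cite[p.~141]{Kat80}. The usual source of entropy in smooth dynamics is a horseshoe, which minimality forbids. On surfaces there is no other source.

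\begin{classical}[Katok \cite{Kat80}]
If a $C^2$ diffeomorphism of a closed manifold has an ergodic measure without zero Lyapunov exponents, then it has a periodic point. In particular, a $C^2$ surface diffeomorphism with positive topological entropy is not minimal.
\end{classical}

\begin{classical}[Herman \cite{Her81}]
There is a minimal real-analytic diffeomorphism of a closed four-dimensional manifold with positive topological entropy.
\end{classical}

To our knowledge, the three-dimensional case has been open since these two results. It is a borderline case. An ergodic measure with positive entropy has a positive and a negative exponent, so only one direction is left to prevent the closing of orbits. Herman's example has two such directions. It is a skew product over a circle rotation, given by an ${\rm SL}(2,\bR)$ cocycle acting on a compact quotient ${\rm SL}(2,\bR)/\Gamma$, and this fiber has a neutral direction of its own.

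We show that one neutral direction is enough. Let $\bT\eqdef\bR/\bZ$. An action of $\bT$ is \emph{locally free} if all its isotropy groups are finite. Throughout, manifolds and actions are $C^\infty$.

\begin{mtheo}\label{thmA}
Every closed connected manifold of dimension at least three with a locally free circle action carries a minimal $C^\infty$ diffeomorphism with positive topological entropy. In particular, this holds for $\bT^3$ and for $\bS^3$.
\end{mtheo}

Hence minimal $C^\infty$ diffeomorphisms with positive entropy exist exactly in the dimensions greater than two. A locally free circle action is the hypothesis under which Fathi and Herman \cite{FH77} proved that minimal diffeomorphisms exist, and Theorem~\ref{thmA} adds to it only the necessary restriction on the dimension. Taking suspensions, one also gets minimal smooth flows with positive entropy on closed four-manifolds.

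The entropy can be visible on a set of positive volume.

\begin{mtheo}\label{thmB}
In dimension three, the diffeomorphism in Theorem~\ref{thmA} can be chosen to preserve an ergodic probability measure which has positive entropy and is absolutely continuous with respect to volume. Its Lyapunov exponents satisfy $\lambda_1>\lambda_2=0>\lambda_3$.
\end{mtheo}

Both statements come from a realization theorem for first return maps. For $d\ge2$, let $G$ be the group of $C^\infty$ diffeomorphisms of $\bR^d$ which are isotopic to the identity through a compactly supported isotopy. Given a rotation $T$ of $\bT$ and $Z\subset\bT$, denote by $T_Z$ the first return map to $Z$.

\begin{mtheo}\label{thmC}
Let $M$ be a closed connected manifold of dimension $d+1\ge3$ with a locally free circle action. Let $g_0\in G$ be supported in a closed ball $B$ and let $\varepsilon>0$. Then there are an irrational rotation $T$, a Borel set $Z\subset\bT$ with $\Leb(Z)>1-\varepsilon$, a smooth embedding $\iota\colon\bT\times\bR^d\to M$, and a minimal $C^\infty$ diffeomorphism $f$ of $M$ such that
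\begin{enumerate}
\item every point of $\iota(Z\times B)$ returns to this set under $f$, and the first return map is $\iota\circ(T_Z\times g_0)\circ\iota^{-1}$,
\item $\htop(f)\ge(1-\varepsilon)\,\htop(g_0|_B)$.
\end{enumerate}
\end{mtheo}

Theorem~\ref{thmC} can be seen as a smooth counterpart of the construction by Rees \cite{Ree81} of a minimal torus homeomorphism with positive entropy, which was developed further by B\'eguin, Crovisier, and Le~Roux \cite{BCL07}. There too, prescribed dynamics is inserted as a first return map over a nowhere dense set of positive measure, but the resulting maps are only continuous. Two smooth results in dimension three are close to ours. Sun \cite{Sun10} proved that a skew product with surface fibers, positive entropy, and a zero entropy base is not uniquely ergodic; this does not decide whether it can be minimal. Lin and Tian \cite{LT26} recently realized arbitrary entropy functions on isolated minimal Cantor sets in dimension at least three; their diffeomorphisms have fixed points.

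Our method is modeled on the \emph{repeat-and-tail} cascades of D\'iaz, Gelfert, and Rams \cite{DGR23,DGR22}, which go back to \cite{GIKN05}. In those works, a word of level $n+1$ consists of many words of level $n$ and a short tail, and the tail corrects the fiber dynamics. The relative lengths of the tails are summable, so most of the entropy survives in the limit. They apply this scheme to construct measures for a given skew product. We apply it to construct the skew product.

Let $g,R\in G$ satisfy $RgR^{-1}=g^{-1}$, and consider a cocycle over a slow rotation which equals $g$ on one arc and $g^{-1}$ on another. In one turn, an orbit reads $g^{-K}g^K=\id$ for some large $K$. Two short insertions, our tails, change this product completely:
\begin{equation}\label{eq:idea}
	(Rg^{-K}R^{-1})\,g^K=g^{2K},\qquad g^{-K}\,(R^{-1}g^KR)=g^{-2K}.
\end{equation}
We let the choice among these three outcomes depend on the starting point. The cocycle induced on a small interval then looks like the initial one, with $g^{2K}$ in place of $g$, and the step can be repeated. The arcs carrying powers of $g$ keep the entropy. The arcs carrying the identity host the next tails, and also the conjugacies which produce minimality. There are two difficulties. First, the interpolation between $g^{\pm1}$ and $\id$ creates unwanted factors, which the tails have to remove exactly. Second, the tails are far from the identity and vary at a very fine scale, yet they must come from $C^\infty$-small perturbations. We obtain them by amplifying exponentially small perturbations, using the relation between translations and homotheties.

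Several ingredients are borrowed. Cancelling hyperbolicity by exchanging expansion and contraction, as in \eqref{eq:idea}, is familiar for matrix cocycles \cite{You97,Boc02,WY13}. Inducing along a continued fraction is the usual renormalization of quasi-periodic cocycles, see \cite{AK06}. The amplification is the exponential distortion of the affine group; compare the use of distortion in groups of diffeomorphisms in \cite{CF06,Avi08}. The last step is the Baire category version \cite{FH77} of the Anosov--Katok method \cite{AK70}, applied to conjugates of our skew product instead of conjugates of a rotation.

Section~\ref{secwords} introduces words in finitely many flows. Section~\ref{seccascade} defines the rotation and the cascade, and is purely algebraic. In Section~\ref{seccocycle} we realize the cascade by one smooth cocycle and compute its first return map. Minimality is obtained in Section~\ref{secminimal}. Theorem~\ref{thmC} is proved in Section~\ref{secproofC}, and Theorems~\ref{thmA} and~\ref{thmB} in Section~\ref{secproofAB}.

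\section{Words in flows}\label{secwords}

This section provides the alphabet for the cascade. We fix $d\ge2$, $g_0$, and $B$ as in Theorem~\ref{thmC}. Products in $G$ are compositions, so the rightmost factor acts first. A map $x\mapsto h(x)\in G$ is \emph{smooth} if $(x,y)\mapsto h(x)y$ is $C^\infty$ and all $h(x)$ are supported in a common compact set.

\subsection{Preliminaries}

\begin{lemma}[Reversible extension]\label{lemrev}
There are $g,R\in G$ with $g|_B=g_0|_B$ and $RgR^{-1}=g^{-1}$.
\end{lemma}

\begin{proof}
The half-turn about a codimension two affine subspace disjoint from $B$ moves $B$ off itself. Cutting off the generator of the rotations about this subspace outside a large ball, we get $R\in G$ with $R(B)\cap B=\emptyset$ and $R^2|_B=\id$. The map $g_1\eqdef Rg_0^{-1}R^{-1}$ is supported in $R(B)$ and satisfies $Rg_1R^{-1}=g_0^{-1}$. For $g\eqdef g_0g_1$ we get $RgR^{-1}=g_1^{-1}g_0^{-1}=g^{-1}$.
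\end{proof}

\begin{lemma}[Amplification]\label{lemaff}
There are compactly supported smooth vector fields $X,Y$ on $\bR^d$ whose flows $(u_t)$ and $(a_t)$ satisfy $u_1\ne\id$ and
\begin{equation}\label{eq:amplify}
	a_{-\lambda}\,u_{e^{-\lambda}t}\,a_\lambda=u_t
	\quad\text{for all }\lambda,t\in\bR.
\end{equation}
\end{lemma}

\begin{proof}
The flows of $\partial/\partial y_1$ and $-\sum_iy_i\,\partial/\partial y_i$ satisfy \eqref{eq:amplify}. Choose an increasing diffeomorphism $\eta\colon(0,1)\to\bR$ with $\eta(r)=\log r$ near $0$ and $\eta(r)=\exp(1/(1-r))$ near $1$. In polar coordinates, $r\omega\mapsto e^{\eta(r)}\omega$ is a diffeomorphism from the open unit ball onto $\bR^d$. Away from the origin, the pullbacks of the two fields are
\[
	X=e^{-\eta(r)}\Big(\frac{\omega_1}{\eta'(r)}\,\partial_r+\Xi\Big),
	\qquad
	Y=-\frac1{\eta'(r)}\,\partial_r,
\]
where $\Xi$ is a smooth vector field on the unit sphere. The functions $e^{-\eta}$ and $1/\eta'$ vanish to infinite order at $r=1$. Hence $X$ and $Y$ extend smoothly by zero.
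\end{proof}

By Thurston's theorem, the group $G$ is simple (\cite{Thu74}, see also \cite[Chapter~2]{Ban97}). It is therefore generated by the conjugates of $u_1$. Thus we can fix $L\ge1$ and finitely many conjugates $(u^j,a^j)$ of the pair of flows $(u,a)$ such that $g$ and $R$ are products of at most $L$ maps $u^j_{\pm1}$. Each pair satisfies \eqref{eq:amplify}. We denote its generators by $X_j$ and $Y_j$.

\subsection{Words and switches}

\begin{definition}[Word, switch]
A \emph{word} of \emph{length} $p$ on an interval is an expression
\[
	W(x)=u^{j_p}_{t_p(x)}\cdots u^{j_1}_{t_1(x)},
\]
where the \emph{time functions} $t_i$ are smooth and take values in $[-1,1]$. Its factors are its \emph{letters}. A \emph{switch} is a word $\Gamma$ on $[0,1]$ whose time functions are affine. We say that it goes \emph{from} $\Gamma(0)$ \emph{to} $\Gamma(1)$.
\end{definition}

Lengths add under pointwise products and do not change under pointwise inverses. We view $g^m$ as a constant word of length at most $L|m|$. Multiplying by $\tau\in[0,1]$ all times in the expressions for $g$ and $R$, we get switches $g(\tau)$ and $R(\tau)$ of length at most $L$ from $\id$ to $g$ and to $R$, respectively.

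We also fix a smooth function $\psi\colon\bR\to[0,1]$ which is $0$ on $(-\infty,1/4]$ and $1$ on $[3/4,\infty)$. The symbol $c(k)$ denotes constants depending only on $k$ and $\psi$.

\section{Cascade of repeat-and-tail words}\label{seccascade}

In Section~\ref{ssecrot} we choose the rotation, and in Section~\ref{ssectow} we describe its towers. Section~\ref{ssecmodel} prescribes what the induced cocycle should be at each level. The tails which lead from one level to the next are found in Section~\ref{ssectails}.

\subsection{Choice of the rotation}\label{ssecrot}

Fix an integer $N\ge40L$; it will be specified in Section~\ref{ssecsetting}. Let $N_0\eqdef N$, $m_0\eqdef1$, and for $n\ge0$
\[
\begin{gathered}
	N_{n+1}\eqdef N_n^{n+10},\qquad
	v_n\eqdef N_{n+1}^2,\qquad
	w_n\eqdef N_n^5v_n,\qquad
	K_n\eqdef N_nw_n,\\
	Q_n\eqdef 2K_n+4w_n,\qquad
	m_{n+1}\eqdef2K_nm_n.
\end{gathered}
\]
Here $K_n$ will be the number of repetitions and $w_n$ the room available for a tail. Since $n+11\le\log N_{n+1}$, for every $k$ we have
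\begin{equation}\label{eq:growth}
	N_n^k/N_{n+1}\to0
	\quad\text{and}\quad
	e^{-N_{n+1}}N_{n+2}^k\to0
	\quad\text{as }n\to\infty.
\end{equation}
Moreover, $Q_n\le3N_n^6v_n\le N_{n+1}^3$, and hence by induction
\begin{equation}\label{eq:mn}
	m_n\le Q_0\cdots Q_{n-1}\le N_n^4.
\end{equation}

The maps $x\mapsto1/(Q_n-x)$ are uniform contractions of $[0,1]$ into $(0,1)$. Hence there are numbers $\beta_n\in(0,1)$ with $1/\beta_n=Q_n-\beta_{n+1}$ for all $n$. They satisfy $1/Q_n<\beta_n<1/(Q_n-1)$. Define
\[
	\alpha\eqdef\beta_0,\qquad T\theta\eqdef\theta+\alpha,\qquad
	\ell_0\eqdef1,\qquad\ell_{n+1}\eqdef\beta_n\ell_n.
\]
Then $\ell_{n+2}=Q_n\ell_{n+1}-\ell_n$, and the above bounds give
\begin{equation}\label{eq:ell}
	N_n^{-4}\le\ell_n,\qquad
	\ell_{n+1}\le N_{n+1}^{-1},\qquad
	N_n^{-11}\le v_n\ell_{n+1}\le1.
\end{equation}

Let $\|\cdot\|$ denote the distance to the nearest integer.

\begin{lemma}\label{lemliouville}
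The number $\alpha$ is irrational. There is a sequence of integers $q\to\infty$, $q\equiv1\pmod N$, along which $q^k\|q\alpha\|\to0$ for every $k$.
\end{lemma}

\begin{proof}
Let $q_0=0$, $q_1=1$, and $q_{n+2}=Q_nq_{n+1}-q_n$. This sequence is increasing, $q_{n+1}\le Q_0\cdots Q_{n-1}\le N_n^4$, and $q_n\alpha\equiv\ell_n\pmod1$. As $0<\ell_n\to0$, the number $\alpha$ is irrational. By \eqref{eq:ell} and \eqref{eq:growth},
\[
	q_{n+1}^k\|q_{n+1}\alpha\|\le N_n^{4k}/N_{n+1}\to0.
\]
Since $N$ divides $Q_n$, we have $q_{n+2}\equiv-q_n$, and so $q_{4j+1}\equiv1\pmod N$.
\end{proof}

\subsection{Towers, plateaus, and windows}\label{ssectow}

Let $I_n\eqdef[0,\ell_n)\subset\bT$. For $\theta\in I_n$, let $r_n(\theta)$ be its first return time to $I_n$ under $T$. The orbit segment $\theta,T\theta,\ldots,T^{r_n(\theta)-1}\theta$ is the \emph{column of level $n$ based at} $\theta$. The columns of a given level partition $\bT$.

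\begin{lemma}\label{lemtower}
For every $n\ge0$ the following holds.
\begin{enumerate}
\item The first return map to $I_n$ is $\theta\mapsto\theta+\ell_{n+1}\bmod\ell_n$.
\item For $s\in[0,1)$, the column of level $n+1$ based at $s\ell_{n+1}$ is the concatenation of the columns of level $n$ based at $(s+i)\ell_{n+1}$, where $i$ runs from $0$ to either $Q_n-2$ or $Q_n-1$.
\item $\ell_n\max r_n\le2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Item (1) is clear for $n=0$. Assume it for $n$, and recall that $\ell_n=(Q_n-\beta_{n+1})\ell_{n+1}$. The point $s\ell_{n+1}$ visits $I_n$ at the points $(s+i)\ell_{n+1}$ as long as $s+i<Q_n-\beta_{n+1}$. The next visit is at $s'\ell_{n+1}\in I_{n+1}$, where $s'=s+\beta_{n+1}\bmod1$. This gives (2) for $n$ and (1) for $n+1$. By (2), $r_n\le Q_0\cdots Q_{n-1}$. Hence $\ell_nr_n\le\prod_jQ_j/(Q_j-1)\le2$.
\end{proof}

For $i=0,\ldots,Q_n-1$, the $i$th \emph{cell} of level $n$ is $[i\ell_{n+1},(i+1)\ell_{n+1})\cap I_n$. The $0$th cell is $I_{n+1}$, and only the last cell is shorter than the others. We group the cells from left to right as follows, indicating the number of cells in each group:
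\[
	\underbrace{\text{window}}_{w_n}\ \ast\
	\underbrace{\Pi_n^+}_{K_n}\ \ast\
	\underbrace{\text{window}}_{w_n}\ \ast\
	\underbrace{\Pi_n^-}_{K_n}\ \ast\
	\underbrace{\text{window}}_{w_n}\ \
	\underbrace{\text{rest}}_{w_n-4}.
\]
Each $\ast$ is a single \emph{transition cell}. We denote the indices of these four cells by $i_{n,1}<\cdots<i_{n,4}$. The intervals $\Pi_n^\pm$ are the \emph{plateaus}, and $\Pi_n\eqdef\Pi_n^+\cup\Pi_n^-$.

\subsection{Model cocycles}\label{ssecmodel}

Let $P_n\eqdef g^{m_n}$. We define inductively four switches
\[
	\Gamma_{n,1}\colon\id\to P_n,\quad
	\Gamma_{n,2}\colon P_n\to\id,\quad
	\Gamma_{n,3}\colon\id\to P_n^{-1},\quad
	\Gamma_{n,4}\colon P_n^{-1}\to\id,
\]
where the arrows indicate the values at $0$ and at $1$. For $n=0$ they are $g(\tau)$, $g(1-\tau)$, $g(\tau)^{-1}$, and $g(1-\tau)^{-1}$. Given those of level $n$, write $P=P_n$, $K=K_n$, $\Gamma_j=\Gamma_{n,j}$, and let
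\[
	U(\tau)\eqdef P^{-1}\Gamma_2(\tau)P^K\Gamma_1(\tau),\qquad
	V(\tau)\eqdef P\,\Gamma_4(\tau)P^{-K}\Gamma_3(\tau),
\]
\[
	\Phi_n(\tau_+,\tau_-,\tau)
	\eqdef R(\tau_+)V(\tau)R(\tau_+)^{-1}\cdot R(\tau_-)^{-1}U(\tau)R(\tau_-).
\]
We have $U(0)=U(1)=P^K$ and $V(0)=V(1)=P^{-K}$. Therefore, by Lemma~\ref{lemrev},
\[
	\Phi_n(0,0,0)=\Phi_n(0,0,1)=\id,\quad
	\Phi_n(1,0,0)=P_{n+1},\quad
	\Phi_n(0,1,0)=P_{n+1}^{-1}.
\]
Hence the following switches have the required endpoints:
\[
\begin{aligned}
	\Gamma_{n+1,1}(\tau)&\eqdef\Phi_n(\tau,0,0),&\qquad
	\Gamma_{n+1,2}(\tau)&\eqdef\Phi_n(1-\tau,0,0),\\
	\Gamma_{n+1,3}(\tau)&\eqdef\Phi_n(0,\tau,0),&
	\Gamma_{n+1,4}(\tau)&\eqdef\Phi_n(0,1-\tau,\tau).
\end{aligned}
\]

\begin{lemma}\label{lemlength}
Each $\Gamma_{n,j}$ has length at most $2Lm_n$.
\end{lemma}

\begin{proof}
This holds for $n=0$. If it holds for $n$, then the switches of level $n+1$ have length at most
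$4L+2Lm_n+8Lm_n+2K_nLm_n\le14Lm_n+Lm_{n+1}\le2Lm_{n+1}$.
\end{proof}

\begin{definition}[Model cocycle]
Define $A_n\colon I_n\to G$ by
\[
	A_n(\theta)\eqdef
	\begin{cases}
	P_n^{\pm1}&\text{on }\Pi_n^\pm,\\
	\Gamma_{n,j}\big(\psi(\theta/\ell_{n+1}-i_{n,j})\big)&\text{on the $j$th transition cell},\\
	\id&\text{elsewhere}.
	\end{cases}
\]
\end{definition}

The map $A_n$ is smooth and equals $\id$ near both ends of $I_n$. In particular, $A_0$ is smooth on $\bT$. Given $n$, consider the following functions from $[0,1)$ to $[0,1]$:
\[
	\sigma_j(s)\eqdef\psi(s/\beta_{n+1}-i_{n+1,j}),\qquad
	\rho_+\eqdef\sigma_1-\sigma_2,\qquad
	\rho_-\eqdef\sigma_3-\sigma_4,\qquad
	\sigma\eqdef\sigma_4.
\]
Going through the groups of cells of level $n+1$, one reads off that
\begin{equation}\label{eq:model}
	A_{n+1}(s\ell_{n+1})=\Phi_n\big(\rho_+(s),\rho_-(s),\sigma(s)\big)
	\quad\text{for all }s\in[0,1).
\end{equation}

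\subsection{Choice of the tails}\label{ssectails}

A column of level $n+1$ meets each transition cell of level $n$ once, and there it picks up the factor $\Gamma_{n,j}(\psi(s))$. The tails replace this factor by $\Gamma_{n,j}(\sigma(s))$, which is a power of $g$ outside a single cell of level $n+1$. They also insert the maps $R^{\pm1}$ of \eqref{eq:idea}. It is essential that their lengths do not involve $K_n$. Let
\[
	J_+\eqdef\id,\qquad J_-\eqdef R^{-1}.
\]

\begin{proposition}[Tails]\label{protails}
For every $n\ge0$ there are words $E_{n,1},E_{n,2},E_{n,3}$ on $\bR$ of length at most $11Lm_n$, whose time functions are $1$-periodic and have $C^k$ norm at most $c(k)\beta_{n+1}^{-k}$ for every $k$, with the following property. For $s\in[0,1)$, the elements
\[
\begin{gathered}
	W_1\eqdef\Gamma_{n,1}(\psi(s))\,E_{n,1}(s),\qquad
	W_3\eqdef E_{n,3}(s)\,\Gamma_{n,4}(\psi(s)),\\
	W_2\eqdef\Gamma_{n,3}(\psi(s))\,E_{n,2}(s)\,\Gamma_{n,2}(\psi(s))
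\end{gathered}
\]
satisfy
\begin{itemize}
\item[(a)] $W_3\,P_n^{-K_n}\,W_2\,P_n^{K_n}\,W_1=A_{n+1}(s\ell_{n+1})$,
\item[(b)] if $s\ell_{n+1}\in\Pi_{n+1}^e$, $e\in\{+,-\}$, then $W_1=J_e^{-1}$ and $W_2=R^{-1}$.
\end{itemize}
\end{proposition}

\begin{proof}
We keep the notation of Section~\ref{ssecmodel}. On $[0,1)$, let
\[
	\kappa(s)\eqdef1-\psi(s/\beta_{n+1}-i_{n+1,4}-1),\qquad
	\widehat\psi\eqdef\kappa\psi,\qquad\widehat\sigma\eqdef\kappa\sigma.
\]
The functions $\widehat\psi,\widehat\sigma,\rho_\pm$ vanish near $0$ and near $1$. So they extend to smooth $1$-periodic functions with values in $[0,1]$ and $C^k$ norm at most $c(k)\beta_{n+1}^{-k}$. Define
\begin{align*}
	E_{n,1}&\eqdef\Gamma_1(\widehat\psi)^{-1}\Gamma_1(\widehat\sigma)\cdot R(\rho_-),\\
	E_{n,2}&\eqdef\Gamma_3(\widehat\psi)^{-1}\Gamma_3(\widehat\sigma)\cdot
		R(\rho_+)^{-1}R(\rho_-)^{-1}P^{-1}\cdot
		\Gamma_2(\widehat\sigma)\Gamma_2(\widehat\psi)^{-1},\\
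	E_{n,3}&\eqdef R(\rho_+)P\cdot\Gamma_4(\widehat\sigma)\Gamma_4(\widehat\psi)^{-1}.
\end{align*}
By Lemma~\ref{lemlength}, their lengths are at most $8Lm_n+2L+Lm_n\le11Lm_n$. Each time function is an affine function, with slope of modulus at most $2$, of one of $\widehat\psi,\widehat\sigma,\rho_\pm$. This gives the bounds on the norms.

If $s\in[0,1)$ and $\kappa(s)\ne1$, then
\[
	s>(i_{n+1,4}+1)\beta_{n+1}>(2K_{n+1}+2w_{n+1})/Q_{n+1}>3/4,
\]
and hence $\psi(s)=\sigma(s)=1$. For such $s$, the four quotients of switches in the above formulas equal $\id$, both with and without the hats. So the hats can be dropped on all of $[0,1)$, and we get
\[
\begin{gathered}
	W_1=\Gamma_1(\sigma)R(\rho_-),\qquad
	W_3=R(\rho_+)P\,\Gamma_4(\sigma),\\
	W_2=\Gamma_3(\sigma)R(\rho_+)^{-1}R(\rho_-)^{-1}P^{-1}\Gamma_2(\sigma).
\end{gathered}
\]
Thus $W_3P^{-K}W_2P^KW_1=\Phi_n(\rho_+,\rho_-,\sigma)$, and (a) follows from \eqref{eq:model}. In (b), the triple $(\rho_+,\rho_-,\sigma)$ is $(1,0,0)$ if $e=+$ and $(0,1,0)$ if $e=-$. The assertion follows from $\Gamma_1(0)=\Gamma_3(0)=\id$ and $\Gamma_2(0)=P$.
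\end{proof}

\section{Realization of the cascade by a smooth cocycle}\label{seccocycle}

We now write the tails of level $n$ into the windows of level $n$. In Section~\ref{ssecslots} this is done by perturbations which tend to zero in every $C^k$ norm. In Section~\ref{ssecinduced} we check that the resulting cocycle induces the models $A_n$. In Section~\ref{ssecZ} we find the set $Z$ of Theorem~\ref{thmC}.

\subsection{Definition and smoothness}\label{ssecslots}

Cut each window of level $n$ into $N_n^5$ \emph{slots}, each made of $v_n$ consecutive cells. Let
\[
	\chi_n(z)\eqdef\psi\big((z+1)/v_n\big)-\psi(z/v_n).
\]
This function has compact support in $(0,v_n)$ and satisfies
\begin{equation}\label{eq:chi}
	\sum_{i\in\bZ}\chi_n(s+i)=1\quad\text{for all }s,
	\qquad
	|\chi_n^{(k)}|\le c(k)\,v_n^{-k-1}\quad\text{for all }k\ge0.
\end{equation}

We define a map $\theta\mapsto\bt_\theta\in G$ slot by slot. Consider a slot of level $n$ whose first cell has index $i_0$. To \emph{load} it with a flow $(b_t)$ and a $1$-periodic function $t$ means to put
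\[
	\bt_\theta\eqdef b_{t(z)\chi_n(z-i_0)},
	\quad\text{where }z=\theta/\ell_{n+1},
\]
for $\theta$ in the slot. By \eqref{eq:chi}, for every $s\in[0,1)$ the product of the maps $\bt_\theta$ over the points $\theta=(s+i)\ell_{n+1}$ of this slot is exactly $b_{t(s)}$.

To load a letter $u^j_{t(\cdot)}$ means to load three consecutive slots, from left to right, with
\[
	\big(a^j,\,N_{n+1}\big),\qquad
	\big(u^j,\,e^{-N_{n+1}}t\big),\qquad
	\big(a^j,\,-N_{n+1}\big).
\]
By \eqref{eq:amplify}, the product over these three slots is $u^j_{t(s)}$.

For $p=1,2,3$, leave the first two slots of the $p$th window of level $n$ empty. Then load the letters of $E_{n,p}$ one after the other, starting with the rightmost letter. There is enough room, since $2+33Lm_n\le35LN_n^4\le N_n^5$ by \eqref{eq:mn}. The interval $I_{n+1}$ is contained in an empty slot of level $n$. Hence the loaded slots of level $n$ lie in $I_n\setminus I_{n+1}$, and different levels do not interfere. Having done this for all $n$, put $\bt_\theta\eqdef\id$ at all remaining points of $\bT$. Note that $\bt_\theta=\id$ at all points of $I_n$ outside the windows of level $n$. Our cocycle is
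\[
	F_\theta\eqdef A_0(\theta)\,\bt_\theta,\qquad
	F^j_\theta\eqdef F_{T^{j-1}\theta}\cdots F_{T\theta}F_\theta.
\]

\begin{proposition}[Smoothness]\label{prosmooth}
The map $\theta\mapsto F_\theta$ is smooth on $\bT$.
\end{proposition}

\begin{proof}
The diffeomorphism $\bt_\theta$ is the time-one map of a vector field
\[
	\sum_j\big(\xi_j(\theta)X_j+\zeta_j(\theta)Y_j\big),
\]
where for each $\theta$ at most one coefficient is nonzero. It is enough to show that these finitely many coefficients are smooth. Each of them is a sum of smooth functions with pairwise disjoint supports, at most one for each loaded slot, and there are finitely many slots at each level.

Consider a slot of level $n$. If it is loaded with some $a^j$, then by \eqref{eq:chi} and \eqref{eq:ell} the $C^k$ norm of the corresponding function of $\theta$ is at most
\[
	c(k)\,N_{n+1}v_n^{-1}(v_n\ell_{n+1})^{-k}\le c(k)\,N_n^{11k}/N_{n+1}.
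\]
If it is loaded with some $u^j$, then by Proposition~\ref{protails} this norm is at most
\[
	c(k)\,e^{-N_{n+1}}(\beta_{n+1}\ell_{n+1})^{-k}
	=c(k)\,e^{-N_{n+1}}\ell_{n+2}^{-k}
	\le c(k)\,e^{-N_{n+1}}N_{n+2}^{4k}.
\]
By \eqref{eq:growth}, both bounds tend to $0$ as $n\to\infty$. As the supports are disjoint, the sums converge in $C^k$ for every $k$.
\end{proof}

\subsection{Induced cocycles}\label{ssecinduced}

\begin{proposition}\label{proinduced}
For every $n\ge0$ and $\theta\in I_n$, we have $F_\theta^{r_n(\theta)}=A_n(\theta)\,\bt_\theta$.
\end{proposition}

\begin{proof}
For $n=0$ this is the definition. Assume it for $n$ and let $\theta=s\ell_{n+1}\in I_{n+1}$. By Lemma~\ref{lemtower}, $F^{r_{n+1}(\theta)}_\theta$ is the product of the maps $A_n(\theta_i)\bt_{\theta_i}$, where $\theta_i=(s+i)\ell_{n+1}$. There is one point $\theta_i$ in each cell, except possibly in the last one, where the factor is $\id$ anyway.

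The $0$th cell contributes $\bt_\theta$. The other cells of the three windows contribute $E_{n,1}(s)$, $E_{n,2}(s)$, and $E_{n,3}(s)$. The $j$th transition cell contributes $\Gamma_{n,j}(\psi(s))$, the plateaus contribute $P_n^{\pm K_n}$, and the rest contributes $\id$. In the order of the cells, the product is
\begin{equation}\label{eq:product}
	W_3\,P_n^{-K_n}\,W_2\,P_n^{K_n}\,W_1\,\bt_\theta.
\end{equation}
By Proposition~\ref{protails}(a), it equals $A_{n+1}(\theta)\bt_\theta$.
\end{proof}

\subsection{The first return map outside the tails}\label{ssecZ}

Let $\Omega_n$ be the union of the columns of level $n$ based in $\Pi_n$, and let
\[
	Z_n\eqdef\Omega_0\cap\cdots\cap\Omega_n,\qquad Z_\infty\eqdef\bigcap_{n\ge0}\Omega_n.
\]
The set $I_n\setminus\Pi_n$ consists of $4w_n$ cells. By Lemma~\ref{lemtower}(3),
\[
	\Leb(\bT\setminus\Omega_n)\le4w_n\ell_{n+1}\max r_n\le8w_n\beta_n\le4/N_n.
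\]
These bounds are summable. Let $Z$ be the set of points of $Z_\infty$ whose forward and backward orbits both visit $Z_\infty$ with frequency $\Leb(Z_\infty)$. By the ergodic theorem,
\begin{equation}\label{eq:Z}
	\Leb(Z)=\Leb(Z_\infty)\ge1-8/N>1/2.
\end{equation}
Along the orbit of a point of $Z$, every visit to $Z_\infty$ is a visit to $Z$. In particular, $T_Z$ is a bijection of $Z$. Note that $Z\subset\Omega_0=\Pi_0$. For $\theta\in\Pi_0^e$, let $J(\theta)\eqdef J_e$.

\begin{proposition}[First return map]\label{proreturn}
If $\theta\in Z$ and $\theta'=T_Z\theta=T^r\theta$, then
\[
	F^r_\theta=J(\theta')\,g\,J(\theta)^{-1}.
\]
\end{proposition}

\begin{proof}
We first describe the cocycle inside one column.

\begin{claim}\label{claimcolumn}
The column of level $n$ based at $\omega\in\Pi_n^e$ contains exactly $m_n$ points of $Z_n$. If they are $T^{p_j}\omega$, with $p_0<\cdots<p_{m_n-1}$, then
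\[
	F_\omega^{p_j}=J(T^{p_j}\omega)\,g^j\,J_e^{-1}.
\]
\end{claim}

\begin{proof}
For $n=0$ the column is $\{\omega\}$ and both sides equal $\id$. Assume the claim for $n$, let $\omega\in\Pi_{n+1}^e$, and write $P=P_n$, $K=K_n$. The column of level $n+1$ based at $\omega$ lies in $\Omega_{n+1}$. So its points in $Z_{n+1}$ are its points in $Z_n$. They lie in the $2K$ columns of level $n$ based at its successive visits $\omega_0,\ldots,\omega_{2K-1}$ to $\Pi_n$. Hence there are $2Km_n=m_{n+1}$ of them.

We have $\omega_i\in\Pi_n^{e_i}$, with $e_i=+$ for $i<K$ and $e_i=-$ for $i\ge K$. The cocycle from $\omega$ to $\omega_i$ is a partial product of \eqref{eq:product}, and $\bt_\omega=\id$. By Proposition~\ref{protails}(b), it is
\[
	P^iJ_e^{-1}\quad\text{if }i<K,\qquad
	P^{-(i-K)}R^{-1}P^KJ_e^{-1}=R^{-1}P^iJ_e^{-1}\quad\text{if }i\ge K.
\]
In both cases it equals $J_{e_i}\,g^{im_n}J_e^{-1}$. Composing with the formula for the column based at $\omega_i$ proves the claim for $n+1$.
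\end{proof}

Note that $\bigcap_nI_n=\{0\}$. A point of the forward orbit of $0$ lies, for large $n$, in the column of level $n$ based at $0\notin\Pi_n$, and so it is not in $Z$. Hence none of the points $T\theta,\ldots,T^r\theta$ is $0$, and for $n$ large none of them is in $I_n$. Then $\theta$ and $\theta'$ lie in the same column of level $n$, which is based in $\Pi_n$.

This column is contained in a single column of each higher level. As it contains $\theta$, it lies in $\Omega_{n'}$ for all $n'\ge n$. So its points in $Z_n$ are exactly its points in $Z$. Thus $\theta=T^{p_j}\omega$ and $\theta'=T^{p_{j+1}}\omega$ for some $j$, and Claim~\ref{claimcolumn} gives the assertion.
\end{proof}

\section{Minimal limits of conjugates}\label{secminimal}

We now put the cocycle into $M$ and show that a generic limit of its conjugates is minimal. The conjugacies will not move the points over $Z$ which carry the entropy. After fixing the setting in Section~\ref{ssecsetting}, we construct two kinds of conjugacies in Sections~\ref{ssecinner} and~\ref{ssecouter}. They are combined in Section~\ref{ssecbaire}.

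\subsection{Setting}\label{ssecsetting}

Let $M$ and $\varepsilon$ be as in Theorem~\ref{thmC}, and denote the circle action by $(\varphi_t)$. Dividing by its finite kernel, we can assume that it is effective.

\begin{definition}[Tube]
A \emph{tube of order} $l$ is an invariant open subset of $M$ identified with the quotient of $\bT\times\bR^d$ by $(\theta,y)\mapsto(\theta+1/l,\gamma y)$, where $\gamma\in{\rm O}(d)$ and $\gamma^l=\id$, in such a way that $\varphi_t(\theta,y)=(\theta+t,y)$.
\end{definition}

We use three standard facts, see \cite{Bre72}. Only finitely many isotropy groups occur. Some orbit is free, since the action is effective, $\bT$ is abelian, and $M$ is connected. Finally, by the slice theorem, every invariant neighborhood of an orbit contains a tube around this orbit whose order is the order of the isotropy group.

The number $L$ depends only on $g_0$ and $B$. We choose $N\ge40L$ such that $8/N<\varepsilon$ and such that $N$ is divisible by the orders of all isotropy groups. Let $T$, $(F_\theta)$, and $Z$ be given by Sections~\ref{seccascade} and~\ref{seccocycle}.

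Fix a tube of order $1$, call it the \emph{main tube}, and write it as $\bT\times\bR^d$. Let $D\subset\bR^d$ be a closed ball containing $B$ and the supports of all $X_j$ and $Y_j$. By Proposition~\ref{prosmooth}, the formulas
\[
	F(\theta,y)\eqdef(T\theta,F_\theta y)\ \text{ on the main tube},\qquad
	F\eqdef\varphi_\alpha\ \text{ outside }\bT\times D
\]
define a $C^\infty$ diffeomorphism of $M$. Let $\cH$ be the group of $C^\infty$ diffeomorphisms of $M$ which fix every point of $Z\times D$, and let
\[
	\cC\eqdef\overline{\{HFH^{-1}\colon H\in\cH\}}\subset\Diff^\infty(M).
\]
As $\Diff^\infty(M)$ is a completely metrizable topological group, $\cC$ is a Baire space. For $O\subset M$, let $\Sat(O)\eqdef\bigcup_{j\in\bZ}F^j(O)$.

\begin{definition}[Spreading]
Given compact sets $C,C'\subset M$, we write $C\rightsquigarrow C'$ if for every open set $O$ with $C\subset\Sat(O)$ there is a sequence $H_n\in\cH$ such that $H_nFH_n^{-1}\to F$ in the $C^\infty$ topology and $C'\subset\Sat(H_n^{-1}(O))$ for all large $n$.
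\end{definition}

\begin{lemma}\label{lemloop}
Let $E\subset\bR^d$ be compact and let $O'\subset\bR^d$ be open and nonempty. There are $\delta>0$ and a smooth map $h\colon\bR\to G$, equal to $\id$ outside $(1/4,3/4)$, such that for every $y\in E$ the set $\{x\in(1/4,3/4)\colon h(x)y\in O'\}$ contains an interval of length $\delta$.
\end{lemma}

\begin{proof}
Since $G$ acts transitively, $E$ is covered by finitely many sets $h_i^{-1}(O')$ with $h_i\in G$. Take a smooth loop in $G$, based at $\id$, which is constantly equal to each $h_i$ on some interval.
\end{proof}

\subsection{Conjugacies in the main tube}\label{ssecinner}

Here we use that the cocycle returns to the identity over the second slot of each level.

\begin{proposition}\label{proinner}
For every point $z$ of the main tube and every closed ball $D_1\supset D$, we have $\{z\}\rightsquigarrow\bT\times D_1$.
\end{proposition}

\begin{proof}
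Let $O$ be open with $z\in\Sat(O)$. Then $O$ meets the main tube. As $T$ is minimal, some $F^j(O)$ meets $\{0\}\times\bR^d$. Hence there are $n_0\ge1$ and an open ball $O'\subset\bR^d$ with
\begin{equation}\label{eq:target}
	\overline{I_{n_0}\times O'}\subset F^j(O).
\end{equation}
Let $h$ and $\delta$ be given by Lemma~\ref{lemloop} for $D_1$ and $O'$.

\smallskip\noindent\textbf{The conjugacy.}
For $n\ge n_0$, let $\Delta_n\eqdef[v_n\ell_{n+1},2v_n\ell_{n+1})$ be the second slot of the first window of level $n$. It is empty and disjoint from $I_{n+1}$. On $\Delta_n$, the first return map to $I_n$ is $\theta\mapsto\theta+\ell_{n+1}$. Since $\alpha$ is irrational, the return time is a constant $r$ on $\Delta_n$. By Proposition~\ref{proinduced},
\begin{equation}\label{eq:trivial}
	F^r(\theta,y)=(\theta+\ell_{n+1},y)\quad\text{for all }\theta\in\Delta_n,\ y\in\bR^d.
\end{equation}
For $\theta\in I_n$, let $h_n(\theta)\eqdef h\big(\theta/(v_n\ell_{n+1})-1\big)$. This equals $\id$ outside the middle half of $\Delta_n$. The intervals $T^i\Delta_n$, $0\le i<r$, are pairwise disjoint. For $\theta\in\Delta_n$ and $1\le i<r$, define
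\begin{equation}\label{eq:Hn}
	H_{n,\theta}\eqdef h_n(\theta),\qquad
	H_{n,T^i\theta}\eqdef F^i_\theta\,h_n(\theta+\ell_{n+1})\,(F^i_\theta)^{-1}.
\end{equation}
Let $H_{n,\theta}\eqdef\id$ outside these intervals. Both expressions in \eqref{eq:Hn} equal $\id$ for $\theta$ near the ends of $\Delta_n$. So $H_n(\theta,y)\eqdef(\theta,H_{n,\theta}y)$ is smooth and compactly supported in the main tube, and it extends by the identity to $M$. The intervals $T^i\Delta_n$ are disjoint from $\Omega_n\supset Z$, and hence $H_n\in\cH$.

\smallskip\noindent\textbf{Convergence.}
The fiber map of $\widetilde F_n\eqdef H_nFH_n^{-1}$ over $\theta$ is $H_{n,T\theta}F_\theta H_{n,\theta}^{-1}$. We have $H_{n,\theta}=h_n(\theta)$ on all of $I_n$. So, by \eqref{eq:trivial}, the second formula in \eqref{eq:Hn} holds also for $i=r$. It follows that the fiber map is $F_\theta$ over $T^i\Delta_n$, $1\le i<r$, and that over $\Delta_n$ it is
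\[
	F_\theta\,h_n(\theta+\ell_{n+1})\,h_n(\theta)^{-1}.
\]
Suppose that $\theta$ lies in none of the intervals $T^i\Delta_n$, $0\le i<r$. Then $T\theta$ lies either in none of them or in $\Delta_n\setminus T^r\Delta_n$, which is the first cell of $\Delta_n$. In both cases $H_{n,T\theta}=H_{n,\theta}=\id$, and the fiber map is again $F_\theta$.

The map $(x,t,y)\mapsto h(x+t)h(x)^{-1}y-y$ is smooth, has bounded derivatives of all orders, and vanishes for $t=0$. We evaluate it at $x=\theta/(v_n\ell_{n+1})-1$ and $t=1/v_n$. Hence, up to a factor independent of $n$, the $C^k$ distance from $F^{-1}\widetilde F_n$ to the identity is at most
\[
	v_n^{-1}(v_n\ell_{n+1})^{-k}\le N_n^{11k}/N_{n+1}^2.
\]
By \eqref{eq:growth}, $\widetilde F_n\to F$.

\smallskip\noindent\textbf{Spreading.}
By \eqref{eq:target} and compactness, for $n$ large we have $I_n\times O'\subset\widetilde F_n^j(O)$. Therefore
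\[
	H_n^{-1}(I_n\times O')\subset F^j(H_n^{-1}(O))\subset\Sat(H_n^{-1}(O)).
\]
The set $\bT\times D_1$ is $F$-invariant. Every orbit in it contains a point $(\theta,y)$ with $y\in D_1$ and $\theta$ in the first cell of $\Delta_n$. By \eqref{eq:trivial}, it also contains $(\theta+i\ell_{n+1},y)$ for $0\le i<v_n$. The corresponding arguments of $h$ run through $[0,1)$ in steps of $1/v_n$. If $1/v_n<\delta$, then $H_n$ sends one of these points into $I_n\times O'$. Hence $\bT\times D_1\subset\Sat(H_n^{-1}(O))$ for all large $n$.
\end{proof}

\subsection{Conjugacies in the other tubes}\label{ssecouter}

Outside $\bT\times D$ the map $F$ belongs to the circle action, and the conjugacies of \cite{AK70,FH77} are available.

\begin{proposition}\label{proouter}
Let $\cT$ be a tube disjoint from $\bT\times D$ whose order $l$ divides $N$. Let $C'\subset\cT$ and $C\subset M$ be compact, with $C\cap\cT\ne\emptyset$. Then $C\rightsquigarrow C\cup C'$.
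\end{proposition}

\begin{proof}
We use the coordinates $(\theta,y)$ of the finite cover $\bT\times\bR^d$ of $\cT$. On $\cT$ we have $F=\varphi_\alpha$. So the $F$-orbit of a point of $\cT$ meets an open set if, and only if, its circle orbit does.

Let $O$ be open with $C\subset\Sat(O)$. Then $O$ meets $\cT$, and the lift of $O\cap\cT$ contains a product $I'\times O'$ of an arc and an open ball. The lift of $C'$ lies in $\bT\times E$ for some compact set $E$. Let $h$ be given by Lemma~\ref{lemloop} for $E$ and $O'$. Define $\widehat h\colon\bR\to G$ by
\[
	\widehat h(x)\eqdef h(lx)\ \text{ for }x\in[0,1/l],\qquad
	\widehat h(x+1/l)=\gamma\,\widehat h(x)\,\gamma^{-1}\ \text{ for all }x.
\]
This map is smooth and $1$-periodic, and $\widehat h(0)=\id$. For $q$ in the sequence of Lemma~\ref{lemliouville}, let
\[
	H_q(\theta,y)\eqdef\big(\theta,\widehat h(q\theta)y\big).
\]
As $q\equiv1\pmod l$, this map commutes with $(\theta,y)\mapsto(\theta+1/l,\gamma y)$. Hence it descends to $\cT$. It is supported in a compact $\varphi$-invariant set $C''\subset\cT$ which does not depend on $q$, and it extends by the identity to an element of $\cH$. On $\cT$,
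\[
	H_qFH_q^{-1}(\theta,y)=\big(\theta+\alpha,\ \widehat h(q\theta+q\alpha)\,\widehat h(q\theta)^{-1}y\big).
\]
Up to a factor independent of $q$, the $C^k$ distance from this map to $F$ is at most $q^k\|q\alpha\|$. Hence $H_qFH_q^{-1}\to F$.

For $q$ large, $\theta\mapsto q\theta$ maps $I'$ onto $\bT$. Then for every $y\in E$ there is $\theta\in I'$ with $H_q(\theta,y)\in I'\times O'$. Thus $C'\subset\Sat(H_q^{-1}(O))$.

It remains to see that no point of $C$ is lost. The orbit of a point of $C\setminus C''$ meets $O$ and is pointwise fixed by $H_q$, so it meets $H_q^{-1}(O)$. By compactness, there is $\delta'>0$ such that for every $(\theta,y)$ in the lift of $C\cap C''$, the circle $\bT\times\{y\}$ has an arc of length $\delta'$ in the lift of $O\cap\cT$. For $q>1/\delta'$ this arc contains a point $(\theta',y)$ with $q\theta'\in\bZ$, and this point is fixed by $H_q$. Thus $C\subset\Sat(H_q^{-1}(O))$.
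\end{proof}

\subsection{Generic minimality}\label{ssecbaire}

\begin{theorem}\label{thegeneric}
The minimal diffeomorphisms form a residual subset of $\cC$.
\end{theorem}

\begin{proof}
For an open set $O\subset M$, let
\[
	\cU(O)\eqdef\Big\{f\in\cC\colon\bigcup_{j\in\bZ}f^j(O)=M\Big\}.
\]
By compactness of $M$, this set is open in $\cC$. For $H\in\cH$, conjugation by $H$ is a homeomorphism of $\cC$ which maps $\cU(H^{-1}(O))$ onto $\cU(O)$.

Call a compact set $C$ \emph{sufficient} if $F\in\overline{\cU(O)}$ for every open set $O$ with $C\subset\Sat(O)$. The set $M$ is sufficient, and so is every compact set containing a sufficient one.

\begin{claim}\label{claimsuff}
If $C\rightsquigarrow C'$ and $C'$ is sufficient, then $C$ is sufficient.
\end{claim}

\begin{proof}
Let $C\subset\Sat(O)$ and let $H_n$ be given by $C\rightsquigarrow C'$. For large $n$ we have $F\in\overline{\cU(H_n^{-1}(O))}$, and hence $H_nFH_n^{-1}\in\overline{\cU(O)}$. Now let $n\to\infty$.
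\end{proof}

Let $C_0\eqdef\bT\times D_1$, where $D_1$ is a closed ball containing $D$ in its interior. The complement of the interior of $C_0$ is compact and disjoint from the invariant compact set $\bT\times D$. So it is covered by finitely many nonempty compact sets $C_1,\ldots,C_p$, each contained in a tube as in Proposition~\ref{proouter}. As $M$ is connected, we can number them so that each $C_i$, $i\ge1$, meets $C_0\cup\cdots\cup C_{i-1}$. By Proposition~\ref{proouter},
\[
	C_0\rightsquigarrow C_0\cup C_1\rightsquigarrow\cdots\rightsquigarrow C_0\cup\cdots\cup C_p=M.
\]
By Claim~\ref{claimsuff}, $C_0$ is sufficient.

We show by induction on $i$ that $\{z\}$ is sufficient for every $z\in C_i$. For $i=0$ this follows from Proposition~\ref{proinner}. For $i\ge1$, the set $C_i$ contains a point of an earlier set, and so it is sufficient. Moreover, $\{z\}\rightsquigarrow C_i$ by Proposition~\ref{proouter}. This completes the induction.

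Thus $F\in\overline{\cU(O)}$ for every nonempty open set $O$. Applying this to $H^{-1}(O)$ and conjugating, we get $HFH^{-1}\in\overline{\cU(O)}$ for all $H\in\cH$. Hence $\cU(O)$ is open and dense in $\cC$. The intersection of these sets over a countable basis of nonempty open sets consists of minimal diffeomorphisms.
\end{proof}

\section{Proof of Theorem \ref{thmC}}\label{secproofC}

We keep the setting of Section~\ref{ssecsetting}. By \eqref{eq:Z}, $\Leb(Z)>1-\varepsilon$. By Theorem~\ref{thegeneric}, there is a minimal $f\in\cC$. Choose a smooth function $\varrho\colon\bT\to[0,1]$ which is $0$ on $\Pi_0^+$ and $1$ on $\Pi_0^-$. In the coordinates of the main tube, let
\[
	\iota(\theta,y)\eqdef\big(\theta,R(\varrho(\theta))^{-1}y\big),\qquad
	\Lambda\eqdef\iota(Z\times B)\subset Z\times D.
\]

\subsection{The first return map}

For $\theta\in Z$ we have $\iota(\theta,y)=(\theta,J(\theta)y)$. Recall that $g=g_0$ on $B$. By Proposition~\ref{proreturn}, the first return map of $F$ to $\Lambda$ is $\iota\circ(T_Z\times g_0)\circ\iota^{-1}$. In particular, for $z=\iota(\theta,y)\in\Lambda$ and $j\ge0$, we have $F^j(z)\in\Lambda$ if, and only if, $T^j\theta\in Z$.

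Every $H\in\cH$ fixes $\Lambda$ pointwise. So, if $z$ and $F^j(z)$ lie in $\Lambda$, then $(HFH^{-1})^j(z)=F^j(z)$. Passing to the limit, we get
\begin{equation}\label{eq:same}
	z,\,F^j(z)\in\Lambda\quad\Longrightarrow\quad f^j(z)=F^j(z).
\end{equation}

We need to exclude that $f$ has additional returns. Assume that $z$ and $z'=f^j(z)$ lie in $\Lambda$, where $j\ge1$. By \eqref{eq:Z}, the forward $F$-orbits of $z$ and $z'$ both visit $\Lambda$ with frequency greater than $1/2$. Hence there is $i\ge0$ such that $F^{i+j}(z)$ and $F^i(z')$ both lie in $\Lambda$. By \eqref{eq:same},
\[
	F^{i+j}(z)=f^{i+j}(z)=f^i(z')=F^i(z'),
\]
and so $F^j(z)=z'\in\Lambda$. Thus $f$ and $F$ have the same return times to $\Lambda$ and the same first return map. This proves item (1).

\subsection{Invariant measures and entropy}\label{ssecmeasure}

Let $\nu$ be a $g_0$-invariant probability measure on $B$. By item (1), the measure $\mu_0\eqdef\iota_\ast(\Leb|_Z\times\nu)$ is invariant under the first return map of $f$ to $\Lambda$. The return time $r$ is the return time of $T$ to $Z$, so $\int r\,d\mu_0=1$ by Kac's formula. Hence
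\begin{equation}\label{eq:mu}
	\mu\eqdef\sum_{j\ge0}f^j_\ast\big(\mu_0|_{\{r>j\}}\big)
\end{equation}
is an $f$-invariant probability measure. It satisfies $\mu|_\Lambda=\mu_0$, and $\mu$-almost every orbit meets $\Lambda$. By Abramov's formula for induced maps, $T_Z$ has zero entropy and
\begin{equation}\label{eq:entropy}
	h(f,\mu)=\Leb(Z)\,h(g_0,\nu).
\end{equation}
Item (2) follows from the variational principle.
\qed

\section{Implications for entropy and proofs of Theorems \ref{thmA} and \ref{thmB}}\label{secproofAB}

It remains to choose $g_0$. By a theorem of Smale \cite{Sma59}, for $d=2$ every compactly supported $C^\infty$ diffeomorphism of the plane belongs to $G$.

\subsection{Proof of Theorem \ref{thmA}}

Let $\dim M=d+1$. Take a compactly supported smooth isotopy $(\phi_t)_{t\in[0,1]}$ of the plane from the identity to a diffeomorphism with a horseshoe. If $d=2$, let $g_0\eqdef\phi_1$. If $d>2$, let $g_0(y,y')\eqdef(\phi_{\chi(y')}(y),y')$, where $\chi\colon\bR^{d-2}\to[0,1]$ is smooth, compactly supported, and satisfies $\chi(0)=1$. In both cases $g_0\in G$ has positive topological entropy. Apply Theorem~\ref{thmC} with $\varepsilon=1/2$.
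\qed

\subsection{Proof of Theorem \ref{thmB}}

Katok \cite{Kat79} constructed a $C^\infty$ diffeomorphism of the closed unit disk $B$ which preserves the normalized area $\nu$, is Bernoulli with respect to $\nu$, and is infinitely tangent to the identity along the boundary. Extended by the identity, it defines $g_0\in G$. Let $f$ be given by Theorem~\ref{thmC} with $\varepsilon=1/2$, and let $\mu$ be the measure \eqref{eq:mu}.

Since $\iota$ is a smooth open embedding and $f$ is a diffeomorphism, $\mu$ is absolutely continuous. By \eqref{eq:entropy}, it has positive entropy. The map $T_Z$ is ergodic and $g_0$ is weakly mixing, so $T_Z\times g_0$ is ergodic, and hence so is $\mu$. Ruelle's inequality for $f$ and $f^{-1}$ gives $\lambda_1>0>\lambda_3$. If $\lambda_2$ were nonzero, then $f$ would have a periodic point by Katok's theorem quoted in the introduction, contradicting minimality.
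\qed

\begin{remark}[Skew products]
Let $M=\bT\times S$, where $S$ is a closed connected manifold of dimension at least two and the circle acts on the first factor. If all tubes are taken to be products, then all conjugacies in Section~\ref{secminimal} preserve the first coordinate, and $\cH$ can be replaced by its subgroup with this property. Then $f$ is a skew product over an irrational rotation. For a surface $S$, this shows that in Sun's theorem \cite{Sun10} the conclusion ``not uniquely ergodic'' cannot be replaced by ``not minimal''.
\end{remark}

\begin{remark}[Limits of the construction]
The examples above are not uniquely ergodic, since different measures $\nu$ give different measures \eqref{eq:mu}. We do not claim that they preserve a smooth volume form or that they can be made real-analytic.
\end{remark}

\end{document}
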